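\documentclass[11pt]{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CCC}{\mathscr C}
\newcommand{\YYY}{\mathscr Y}
\newcommand{\Mem}{\mathsf{Mem}}
\newcommand{\Tr}{\mathsf T}
\newcommand{\gloss}[1]{\quad{\normalfont\itshape\normalsize(#1)}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{A bounded-memory game for\\ monadically dependent graph classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph class is monadically dependent if no first-order transduction produces all graphs from it. Among hereditary classes, this is the limit of tractable first-order model checking. The known recursive decompositions of these classes have width $n^{o(1)}$. We give a recursive characterization whose width is constant. We extend the flip-width game by letting the pursuer remember several of the balls that confined the evader, and prove that a class is monadically dependent if and only if, for every radius, the pursuer wins with flips of bounded size and boundedly many remembered balls. Remembering one ball gives bounded flip-width. Each further ball gives a strictly larger family of classes, closed under transductions.
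\end{abstract}

\section{Introduction}

An algorithmic meta-theorem states that all problems expressible in some logic are tractable on all graph classes with some structural property. Such theorems usually rest on a way of taking graphs apart at bounded cost. Courcelle's theorem~\cite{Cou} uses tree decompositions of bounded width. The model-checking algorithm for first-order logic on nowhere dense classes~\cite{GKS} uses a game that ends after a bounded number of rounds. This paper gives a description of this kind for the most general classes on which first-order logic is well behaved.

\medskip\noindent\textbf{Transductions and monadic dependence.}
Gajarsk\'y, Kreutzer, Ne\v set\v ril, Ossona de Mendez, Pilipczuk, Siebertz and Toru\'nczyk~\cite{SBE} proposed to study dense classes through first-order transductions. They characterized the transductions of bounded expansion classes by low shrubdepth covers. They also pointed to two wider goals: to find the structural property that governs tractability, and to find a hierarchy of dense classes comparable to the sparse one.

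The property has turned out to be \emph{monadic dependence}, a notion of Baldwin and Shelah~\cite{BS}. Dreier, M\"ahlmann and Toru\'nczyk recently showed that first-order model checking is fixed-parameter tractable on monadically dependent graph classes~\cite{DMT26}. It is $\mathrm{AW}[*]$-hard on all other hereditary graph classes~\cite{DMT24}.

Combinatorial descriptions of these classes are of two kinds. Flip-breakability~\cite{DMT24} and flip-separability~\cite{Sep} have constant bounds, but describe a single separation. The theorem of Dreier, M\"ahlmann, Pilipczuk and Toru\'nczyk~\cite{DMPT} decomposes the whole graph, but bounds its merge-width~\cite{DT} only by $n^{o(1)}$. Merge-width is unbounded already on some nowhere dense classes, so a constant bound requires a different notion.

\medskip\noindent\textbf{Covers and games.}
A cover by boundedly many pieces, as in~\cite{SBE}, need not simplify a graph. If the $N$th lexicographic power of $F$ is covered by $N$ sets, then one of them contains an induced copy of $F$. One therefore covers recursively, and recursive covers are conveniently described by games.

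Two such games are known for dense graphs. In both, a pursuer called Flipper applies \emph{flips}, which complement the edges between a few sets of vertices, and his opponent is confined to balls in the flipped graphs. In the Flipper game~\cite{Flipper}, all past restrictions stay in force and the number of rounds is bounded. It characterizes monadic stability, which excludes large half-graphs. In the flip-width game~\cite{Tor}, the number of rounds is unbounded and only the latest ball is in force. It handles bounded twin-width and structurally bounded expansion, but fails on graphs of large girth and large degree.

\medskip\noindent\textbf{Our contributions.}
We let the game last arbitrarily long, and let Flipper keep in force at most $m$ past balls of his choice. Theorem~\ref{thm:main} states that a class is monadically dependent if and only if, for every radius, Flipper wins with a constant $m$ and flips of constant size (see Figure~\ref{fig}). The class need not be hereditary. To our knowledge, this is the first characterization of monadic dependence by a pursuit game or recursive decomposition of constant width.

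\begin{figure}[ht]
\centering
\begin{tabular}{lll}
\emph{rounds} & \emph{balls in force} & \emph{property characterized}\\ \hline
bounded & all & monadic stability~\cite{Flipper}\\
unbounded & one & bounded flip-width~\cite{Tor}\\
unbounded & boundedly many & monadic dependence (Theorem~\ref{thm:main})
\end{tabular}
\caption{Games with flips of bounded size. The first row uses the rules of~\cite{Flipper}.}
\label{fig}
\end{figure}

Theorem~\ref{thm:hier} shows that memory cannot be traded for larger flips. For each $m$, the classes on which $m$ balls suffice are closed under transductions, and these families form a strictly increasing chain. All classes of bounded twin-width or structurally bounded expansion lie at its first level.

We use flip-separability~\cite{Sep} as a black box. Iterating it wins the game in $O(\log n)$ rounds, with a new ball to remember in each round. The work lies in forgetting. We halve both the remaining region and the set of old parameters that still affect it. This is the device used to approximate treewidth~\cite{RS,Reed}. We then show that the old balls have only boundedly many traces near the evader, and that one further flip keeps her in that vicinity. The layered sets in this step resemble the insulators of~\cite{DMT24}. The results are structural and do not give a faster model-checking algorithm.

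\medskip\noindent\textbf{Organization.}
Section~\ref{sec:prelim} recalls the three results on which the main proof depends. Section~\ref{sec:main} states the theorems and derives them from statements proved in Sections~\ref{sec:descent}--\ref{sec:lower}. Section~\ref{sec:alg} discusses how to compute strategies, and Section~\ref{sec:concl} concludes. Lemmas marked $(\star)$ are proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Basic notation.}
Graphs are finite, simple and nonempty. We write $B^r_G(v)$ for the set of vertices at distance at most $r$ from $v$ in $G$. Logarithms are binary. Vertices $u,u'$ \emph{agree on} a vertex $w\notin\{u,u'\}$ if both or neither are adjacent to $w$. A class is \emph{biclique-free} if it excludes some $K_{t,t}$ as a subgraph.

\subsection{Flips and types}

Let $\mathcal P$ be a partition of $V(G)$, and choose a symmetric relation $F\subseteq\mathcal P\times\mathcal P$. Invert the adjacency of every two distinct vertices whose parts are related by $F$. The result is a \emph{$\mathcal P$-flip} of $G$. It is a \emph{$k$-flip} if $|\mathcal P|\le k$.

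For $S\subseteq V(G)$, write $u\equiv_S u'$ if either $u=u'$, or $u,u'\notin S$ and they agree on all vertices of $S$. The classes of $\equiv_S$ are the \emph{$S$-types}. There are at most $|S|+2^{|S|}$ of them. A flip for this partition is an \emph{$S$-flip}, and is called \emph{$s$-definable} if $|S|\le s$. For instance, \emph{isolating} $S$, that is, deleting all edges incident with $S$, is an $S$-flip.

If $u\equiv_S u'$, then an $S$-flip inverts both or neither of the pairs $uw$ and $u'w$. This gives the following.

\begin{observation}\label{obs}
Let $H$ be an $S$-flip of $G$, let $u\equiv_S u'$, and let $w\notin\{u,u'\}$. Then $u,u'$ agree on $w$ in $H$ if and only if they agree on $w$ in $G$.
\end{observation}

\subsection{Transductions}

Let $G^{(c)}$ consist of $c$ disjoint copies of $G$, with additional edges joining all copies of the same vertex. A \emph{transduction} $\Tr$ is given by a number $c$ and a symmetric first-order formula $\varphi(x,y)$ that uses adjacency and some unary predicates. The set $\Tr(G)$ consists of the graphs obtained as follows: interpret the predicates arbitrarily in $G^{(c)}$, form the graph whose edges are the pairs of distinct vertices satisfying $\varphi$, and take an induced subgraph.

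We use the following standard consequence of Gaifman's locality theorem.

\begin{fact}[\cite{Gai,LocCW}]\label{fact:loc}
For every $q$ there is $\rho\ge1$ such that for every $p$ there is $p'$ with the following property. Let $H$ be a graph with $p$ unary predicates and let $\varphi(x,y)$ have quantifier rank at most $q$. Then $V(H)$ has a partition into at most $p'$ parts such that, for $u,v$ at distance more than $\rho$, the truth of $\varphi(u,v)$ depends only on the parts of $u$ and $v$.
\end{fact}

\subsection{Monadic dependence}

A class $\CCC$ is \emph{monadically dependent} if there is no transduction $\Tr$ such that every graph belongs, up to isomorphism, to $\Tr(G)$ for some $G\in\CCC$. Such classes are flip-separable.

\begin{fact}[\cite{Sep}]\label{fact:sep}
Let $\CCC$ be monadically dependent. For all $r$ and $\varepsilon>0$ there is $k$ with the following property. For every $G\in\CCC$ and all weights $\mu\colon V(G)\to\mathbb R_{\ge0}$, some $k$-flip $H$ of $G$ satisfies $\mu(B^r_H(v))\le\varepsilon\mu(V(G))$ for every $v$ with $\mu(v)\le\varepsilon\mu(V(G))$.
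\end{fact}

The \emph{VC-dimension} of a graph is the largest size of a set $X$ such that every subset of $X$ is the intersection of $X$ with a neighborhood. It is bounded on every monadically dependent class. Under this assumption, flips can be made definable.

\begin{fact}[\cite{Tor}, building on~\cite{LocCW}]\label{fact:def}
For all $d,k$ there is $s$ with the following property. If $G$ has VC-dimension at most $d$ and $H$ is a $k$-flip of $G$, then some $s$-definable flip $H'$ of $G$ satisfies $B^r_{H'}(v)\subseteq B^{5r}_H(v)$ for all $r$ and $v$.
\end{fact}

\section{Main results}\label{sec:main}

\begin{definition}
Let $r,k,m\ge1$. The \emph{$(r,k,m)$-game} on a graph $G$ is played by Flipper and Runner. Flipper holds a list of sets, initially empty. The \emph{arena} is the intersection of these sets, or $V(G)$ if there are none. A round has three steps.
\begin{enumerate}
\item Flipper announces a $k$-flip $H$ of $G$.
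\item Runner picks a vertex $v$ in the arena.
\item The ball $B^r_H(v)$ is added to the list. Flipper then discards any entries he wishes, leaving at most $m$.
\end{enumerate}
Flipper wins if the arena becomes a single vertex. We call $r$ the \emph{radius}, $k$ the \emph{width} and $m$ the \emph{memory}.
\end{definition}

Each flip is applied to the original graph, so flips do not accumulate. Distances are measured in the whole flipped graph. The arena always contains Runner's latest vertex. We say that Flipper \emph{wins the game} if he has a winning strategy.

\begin{example}
Suppose $G$ has girth more than $4r+1$. Then Flipper wins the $(r,3,2)$-game. He announces $G$ and keeps the resulting ball $B^r_G(v)$ forever. The set $B^{2r}_G(v)$ induces a tree, which we root at $v$. When the arena lies in the subtree rooted at $p$, Flipper isolates $p$ and keeps the new ball as his second entry. The arena is then $\{p\}$ or lies in the subtree of a child of $p$.
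\end{example}

\begin{theorem}\label{thm:main}
The following are equivalent for a class of graphs $\CCC$.
\begin{enumerate}
\item[(1)] $\CCC$ is monadically dependent.
\item[(2)] For every $r$ there are $k,m$ such that Flipper wins the $(r,k,m)$-game on every graph in $\CCC$.
\item[(3)] For every $r$ there are $s,m$ such that, on every $n$-vertex graph in $\CCC$, Flipper wins the game of radius $r$ and memory $m$ within $2\lceil\log n\rceil+1$ rounds, using only $s$-definable flips.
\end{enumerate}
\end{theorem}

Let $\Mem_m$ be the family of classes $\CCC$ such that for every $r$ there is $k$ for which Flipper wins the $(r,k,m)$-game on every graph in $\CCC$.

\begin{theorem}\label{thm:hier}
The family $\Mem_1$ consists of the classes of bounded flip-width. Each family $\Mem_m$ is closed under transductions, and
\[
\Mem_1\subsetneq\Mem_2\subsetneq\Mem_3\subsetneq\cdots.
\]
\end{theorem}

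We now state the ingredients. The following notion records everything that Flipper would know if he forgot nothing.

\begin{definition}
A \emph{descent} of length $t$ in $G$ is a sequence $(S_j,H_j,v_j)_{j=1}^t$, where $H_j$ is an $S_j$-flip of $G$ and $v_j\in V(G)$. Its \emph{parameter set} and its \emph{regions} are
\[
A_t=\bigcup_{j\le t}\bigl(S_j\cup\{v_j\}\bigr),
\qquad
Z^i_t=\bigcap_{j\le t}B^i_{H_j}(v_j)\quad(i\ge0),
\]
with $Z^i_0=V(G)$. The descent is \emph{$(\ell,\tau)$-narrow} if $Z^\ell_t$ meets at most $\tau$ of the $A_t$-types.
\end{definition}

The parameter set may grow without bound. Nevertheless, the flips can be chosen so that few types remain in the region.

\begin{proposition}\label{pro:descent}
Let $\CCC$ be monadically dependent. For every $\ell$ there are $s,\tau$ with the following property. For every $n$-vertex graph $G\in\CCC$ there is a rule that chooses $S_t$ and $H_t$, with $|S_t|\le s$, from the first $t-1$ entries of a descent. However the vertices $v_t$ are chosen, for every $t$ the resulting descent of length $t$ is $(\ell,\tau)$-narrow and satisfies $|Z^\ell_t|\le\max(2,n/2^t)$.
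\end{proposition}

The next two lemmas hold in all graphs. The first says that, near the region, almost all balls of a narrow descent are repetitions.

\begin{lemma}\label{lem:traces}
In a $(7r,\tau)$-narrow descent of length $t$, the sets $B^r_{H_j}(v_j)\cap Z^{6r}_t$ for $j\le t$ take at most $M=(\tau+1)2^{\tau^2+r\tau}$ distinct values.
\end{lemma}

This does not yet allow Flipper to discard the repetitions, since they may be needed to exclude vertices outside $Z^{6r}_t$. A single new flip excludes all those vertices.

\begin{lemma}\label{lem:wall}
For all $r,\tau$ there is $k$ with the following property. For every $(7r,\tau)$-narrow descent of length $t$ in a graph $G$, some $k$-flip $K$ of $G$ satisfies $B^{5r}_K(v)\subseteq Z^{6r}_t$ for all $v\in Z^r_t$.
\end{lemma}

The converse implication and the hierarchy rest on two further statements.

\begin{proposition}\label{pro:trans}
For every transduction $\Tr$ there is $\rho$ such that for every $k$ there is $k'$ with the following property. For all $r,m$, if Flipper wins the $(\rho r,k,m)$-game on $G$, then he wins the $(r,k',m)$-game on every graph in $\Tr(G)$.
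\end{proposition}

\begin{proposition}\label{pro:lower}
\begin{enumerate}
\item[(a)] For all $k,m$ there is a graph on which Flipper does not win the $(6,k,m)$-game.
\item[(b)] For every $m\ge1$ there is a biclique-free class in $\Mem_{m+1}\setminus\Mem_m$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (3) implies (2). By Proposition~\ref{pro:trans}, property (2) is preserved by transductions. By Proposition~\ref{pro:lower}(a), the class of all graphs lacks it. Hence (2) implies (1).

Assume (1) and fix $r$. Take $s_0,\tau$ from Proposition~\ref{pro:descent} for $\ell=7r$, and take $M$ from Lemma~\ref{lem:traces}. By Lemma~\ref{lem:wall} and Fact~\ref{fact:def}, there is $s_1$ such that every $(7r,\tau)$-narrow descent in a graph of $\CCC$ has an $s_1$-definable flip $K$ with
\[
B^r_K(v)\subseteq Z^{6r}_t\qquad\text{for all }v\in Z^r_t .
\]
Call such a flip a \emph{wall}. Put $s=\max(s_0,s_1,2)$ and $m=M+2$.

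Flipper plays in phases of two rounds. Each phase adds one entry to a descent built by the rule of Proposition~\ref{pro:descent}. Write $B_j=B^r_{H_j}(v_j)$. After phase $t\ge1$, his list will consist of
\begin{itemize}
\item one ball contained in $Z^{6r}_t$, called the \emph{wall ball}, and
\item at most $M$ of the balls $B_1,\dots,B_t$, such that each of $B_1,\dots,B_t$ has the same intersection with $Z^{6r}_t$ as one of these.
\end{itemize}
A vertex of the arena then lies in $Z^{6r}_t$ and in all the retained balls, and therefore in all of $B_1,\dots,B_t$. So the arena is contained in $Z^r_t$. This containment also holds for $t=0$.

In the first round of phase $t+1$, Flipper announces the flip $H_{t+1}$ given by the rule. He takes Runner's answer as $v_{t+1}$ and discards nothing. He now holds at most $M+2$ balls, and the arena is contained in $Z^r_t\cap B_{t+1}=Z^r_{t+1}$.

In the second round he announces a wall for the extended descent. Runner answers in $Z^r_{t+1}$, so the new ball lies in $Z^{6r}_{t+1}$. It replaces the old wall ball. Among the balls $B_j$ in his list, Flipper keeps one for each value of $B_j\cap Z^{6r}_{t+1}$. By Lemma~\ref{lem:traces}, at most $M$ remain. Balls discarded in earlier phases are still represented, because $Z^{6r}_{t+1}\subseteq Z^{6r}_t$. This restores the invariant.

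After $\lceil\log n\rceil$ phases the arena has at most two vertices. Flipper isolates them and keeps the new ball, which is a singleton.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hier}]
Closure and strictness are Propositions~\ref{pro:trans} and~\ref{pro:lower}(b). The flip-width game of~\cite{Tor} is the $(r,k,1)$-game in which Flipper starts by announcing $G$ and always keeps the newest ball. Neither requirement weakens him. The opening move only restricts Runner's next choice. Moreover, a strategy that minimizes the worst-case number of remaining rounds never returns to an earlier position. With memory one, such a strategy always keeps the newest ball.
\end{proof}

The proof also has a static form. It gives a balanced hierarchy of overlapping pieces, each of which is cut off from the distant part of the graph at constant cost.

\begin{corollary}
Let $\CCC$ be monadically dependent. For every $r$ there is $k$ such that every $n$-vertex graph $G\in\CCC$ has a rooted tree of depth $\lceil\log n\rceil$ with the following properties. Each node carries sets $X\subseteq U\subseteq V(G)$, both equal to $V(G)$ at the root, and both shrinking along branches. At a node of depth $t$:
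\begin{enumerate}
\item $|U|\le\max(2,n/2^t)$;
\item in some $k$-flip of $G$, the set $X$ is at distance more than $r$ from $V(G)\setminus U$;
\item unless the node is a leaf, there is a $k$-flip $H$ of $G$ such that for every $v\in X$, the set $X\cap B^r_H(v)$ is the first set of a child.
\end{enumerate}
\end{corollary}
\begin{proof}
The nodes are the descents of length at most $\lceil\log n\rceil$ that follow the rule of Proposition~\ref{pro:descent} for $\ell=7r$ and satisfy $v_j\in Z^r_{j-1}$ for all $j$. Put $X=Z^r_t$ and $U=Z^{7r}_t$, and apply Lemma~\ref{lem:wall}.
\end{proof}

\section{Proof of Proposition~\ref{pro:descent}\gloss{few types along a descent}}\label{sec:descent}

We first separate two sets at once.

\begin{lemma}\label{lem:halve}
Let $\CCC$ be monadically dependent. For every $\ell$ there is $s$ with the following property. For all $G\in\CCC$ and $X,W\subseteq V(G)$, there is an $s$-definable flip of $G$ in which every ball of radius $\ell+1$ contains at most $\max(2,|X|/2)$ vertices of $X$ and at most $\max(2,|W|/2)$ vertices of $W$.
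\end{lemma}
\begin{proof}
If $G$ has fewer than ten vertices, isolate them all. Otherwise enlarge $X$ and $W$ to sets $X'$ and $W'$ of sizes $\max(10,|X|)$ and $\max(10,|W|)$. Let $\mu$ be the sum of the uniform probability distributions on $X'$ and on $W'$. The total weight is $2$, and each vertex has weight at most $1/5$.

Fact~\ref{fact:sep}, with $\varepsilon=1/8$, gives a flip of bounded size in which all balls of radius $5(\ell+1)$ have weight at most $1/4$. Fact~\ref{fact:def} turns it into an $s$-definable flip in which all balls of radius $\ell+1$ have weight at most $1/4$. Such a ball contains at most $\lfloor|X'|/4\rfloor\le\max(2,|X|/2)$ vertices of $X$, and likewise for $W$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:descent}]
Take $s$ from Lemma~\ref{lem:halve}. The rule maintains a set $W_t\subseteq A_t$ of \emph{live} parameters, with $W_0=\emptyset$. At step $t$, apply the lemma to $X=Z^\ell_{t-1}$ and $W=W_{t-1}$. This gives $S_t$ and an $S_t$-flip $H_t$. Once $v_t$ is known, put
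\[
W_t=\bigl(W_{t-1}\cap B^{\ell+1}_{H_t}(v_t)\bigr)\cup S_t\cup\{v_t\}.
\]
By the choice of $H_t$,
\[
|Z^\ell_t|\le\max(2,|Z^\ell_{t-1}|/2)
\qquad\text{and}\qquad
|W_t|\le\max(2,|W_{t-1}|/2)+s+1.
\]
By induction, $|Z^\ell_t|\le\max(2,n/2^t)$ and $|W_t|\le2s+4$.

We claim that for all $u,u'\in Z^\ell_t$,
\begin{equation}\label{eq:live}
u\equiv_{W_t}u'\quad\Longrightarrow\quad u\equiv_{A_t}u'.
\end{equation}
This is trivial for $t=0$. Let $t\ge1$, and let $u,u'\in Z^\ell_t$ be distinct with $u\equiv_{W_t}u'$. In particular, $u$ and $u'$ have the same type over $S_t\cup\{v_t\}$.

Consider $w\in W_{t-1}\setminus W_t$. In $H_t$, the vertex $w$ is at distance more than $\ell+1$ from $v_t$, while $u$ and $u'$ are at distance at most $\ell$. So $w$ differs from both and is adjacent to neither in $H_t$. By Observation~\ref{obs}, $u$ and $u'$ agree on $w$ in $G$. It follows that $u\equiv_{W_{t-1}}u'$. Since $Z^\ell_t\subseteq Z^\ell_{t-1}$, induction gives $u\equiv_{A_{t-1}}u'$. As $A_t=A_{t-1}\cup S_t\cup\{v_t\}$, this proves~\eqref{eq:live}.

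Thus the descent is $(\ell,\tau)$-narrow for $\tau=2s+4+2^{2s+4}$.
\end{proof}

\section{Proofs of Lemmas~\ref{lem:traces} and~\ref{lem:wall}\gloss{repeated balls and walls}}

Fix a $(7r,\tau)$-narrow descent of length $t$ in $G$. We omit the subscript $t$, and \emph{type} means $A_t$-type. The regions $Z^0\subseteq Z^1\subseteq\cdots$ come from many different flips, but they behave like the balls of one.

\begin{lemma}\label{lem:layers}
Let $u,u'\in Z^i$ have the same type and let $w\notin Z^{i+1}$. Then $u,u'$ agree on $w$ in $G$ and in every $H_j$.
\end{lemma}
\begin{proof}
Choose $h\le t$ with $w\notin B^{i+1}_{H_h}(v_h)$. Since $u,u'\in B^i_{H_h}(v_h)$, neither is equal to $w$ or adjacent to $w$ in $H_h$. We have $u\equiv_{S_j}u'$ for every $j$. Observation~\ref{obs} therefore transfers their agreement on $w$ from $H_h$ to $G$, and from $G$ to every $H_j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:traces}]
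Let $\mathcal Q$ be the partition of $Z^{7r}$ into types, so that $|\mathcal Q|\le\tau$. Fix $j\le t$. For $0\le i\le r$, put
\[
C^i=B^i_{H_j}(v_j)\qquad\text{and}\qquad T^i=C^i\cap Z^{7r-i}.
\]
We must count the possible values of $T^r$. Associate the following data with $j$.
\begin{itemize}
\item The graph $H_j[Z^{7r}]$. It is a $\mathcal Q$-flip of $G[Z^{7r}]$, so there are at most $2^{\tau^2}$ possibilities.
\item The set $T^0=\{v_j\}\cap Z^{7r}$. Since $v_j$ is a parameter, this set is empty or a part of $\mathcal Q$. There are at most $\tau+1$ possibilities.
\item For $1\le i\le r$, the set $\mathcal E^i$ of those parts of $\mathcal Q$ that contain a vertex of $Z^{7r-i}$ with an $H_j$-neighbor in $C^{i-1}\setminus Z^{7r-i+1}$. There are at most $2^{r\tau}$ possibilities in total.
\end{itemize}
It suffices to show that these data determine $T^1,\dots,T^r$ in turn.

Let $u\in Z^{7r-i}$, where $i\ge1$. Then $u\in C^i$ if and only if one of the following holds:
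\begin{enumerate}
\item[(i)] $u$ belongs to $T^{i-1}$ or has an $H_j$-neighbor in $T^{i-1}$;
\item[(ii)] $u$ has an $H_j$-neighbor in $C^{i-1}\setminus Z^{7r-i+1}$.
\end{enumerate}
Condition (i) is determined by $T^{i-1}$ and $H_j[Z^{7r}]$. By Lemma~\ref{lem:layers}, condition (ii) holds exactly when the part containing $u$ belongs to $\mathcal E^i$. Hence $T^i$ is determined.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:wall}]
The \emph{level} of a vertex is the least $i\in\{r,\dots,6r\}$ for which it lies in $Z^i$, or $6r+1$ if there is no such $i$. Group the vertices of level less than $6r$ by level and type, and let $R$ contain one vertex from each group. Then $|R|\le5r\tau$.

Partition $V(G)$ by level, by group where this is defined, and by neighborhood in $R$. There are at most $k=(5r+2)\tau2^{5r\tau}$ parts.

Let $P$ be a part of level $i$, and let $P'$ be a part of level at least $i+2$. Then $i<6r$, so $P$ lies in one group. Let $q\in R$ be the representative of that group. For $u\in P$ and $w\in P'$, Lemma~\ref{lem:layers} shows that $u$ and $q$ agree on $w$. All vertices of $P'$ have the same adjacency to $q$. So either all or none of the pairs between $P$ and $P'$ are edges of $G$.

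Obtain $K$ by flipping those pairs $P,P'$ as above for which all are edges. Every edge of $K$ joins vertices whose levels differ by at most one. A path of length at most $5r$ that starts at level $r$ therefore ends in $Z^{6r}$.
\end{proof}

\section{Proof of Proposition~\ref{pro:trans}\gloss{transductions preserve memory}}\label{sec:trans}

We follow the argument for flip-width in~\cite{Tor}. Its basic step will be used several times.

Suppose Flipper wins a game of radius $r$ on $G$, and let $\pi\colon V(G')\to V(G)$ be a map. Suppose that each flip $H$ he may announce has a \emph{companion} flip $H'$ of $G'$ such that
\[
\pi\bigl(B^{r'}_{H'}(v)\bigr)\subseteq B^r_H(\pi(v))
\]
for every vertex $v$ that Runner can pick. In the game of radius $r'$ on $G'$, Flipper can then \emph{simulate} his strategy. He announces companions, reads Runner's move $v$ as $\pi(v)$, and discards the corresponding balls. The map $\pi$ always sends the real arena into the simulated one, so the simulated moves are legal. Eventually the real arena lies in one fiber of $\pi$. No extra memory is used. Taking $\pi$ to be an inclusion shows that winning a game passes to induced subgraphs.

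\begin{proof}[Proof of Proposition~\ref{pro:trans}]
Let $\Tr$ be given by $c$ and $\varphi$, and take $\rho$ from Fact~\ref{fact:loc} for the quantifier rank of $\varphi$. Let $G'\in\Tr(G)$, and let $\pi$ send each vertex of $G'$ to the vertex of which it is a copy.

Let $H$ be a $k$-flip of $G$. Then $H^{(c)}$ is a $ck$-flip of $G^{(c)}$. Give $H^{(c)}$ the predicates used to produce $G'$, and further predicates for the parts of this flip. Adjacency in $G^{(c)}$ now has a quantifier-free definition in $H^{(c)}$. So the edges of $G'$ are defined there by a formula of the same quantifier rank as $\varphi$.

Fact~\ref{fact:loc} gives a partition of $V(G')$, of size bounded in terms of $k$ and $\Tr$, that determines adjacency in $G'$ for pairs at distance more than $\rho$ in $H^{(c)}$. Flip those pairs of parts between which there is such a distant edge, and call the result $H'$. Every edge of $H'$ joins vertices at distance at most $\rho$ in $H^{(c)}$. Their images under $\pi$ are at distance at most $\rho$ in $H$. Hence $\pi(B^r_{H'}(v))\subseteq B^{\rho r}_H(\pi(v))$.

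By simulation, Flipper confines Runner to one fiber of $\pi$. It has at most $c$ vertices, and he isolates them in the next round.
\end{proof}

\section{Proof of Proposition~\ref{pro:lower}\gloss{lower bounds on memory}}\label{sec:lower}

\subsection{From flips to deletions}

In biclique-free graphs, flips separate no better than vertex deletions. This principle is known, see~\cite{Sep,Sparse}. We need the following form of it.

\begin{lemma}[$\star$]\label{lem:delete}
For all $k,t$ there is $d\ge1$ with the following property. If $G$ has no $K_{t,t}$ subgraph and $H$ is a $k$-flip of $G$, then there is a set $D$ of at most $d$ vertices such that the ends of every edge of $G-D$ are at distance at most $3$ in $H$.
\end{lemma}

The \emph{$(\rho,d,m)$-deletion game} is the following variant of our game. Flipper announces a set $D$ of at most $d$ vertices. Runner must pick a vertex $v\notin D$ in the arena. The new ball is $B^\rho_{G-D}(v)$, and Flipper keeps at most $m$ balls. We allow $\rho=m=0$. Runner \emph{survives} if she can ensure that she always has a move.

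Let $G$ and $d$ be as in Lemma~\ref{lem:delete}, and let $\rho,m\ge1$. If Runner survives the $(\rho,d,m)$-deletion game, then Flipper does not win the $(3\rho,k,m)$-game. Indeed, Runner answers each flip $H$ as she would answer its set $D$. Since $B^\rho_{G-D}(v)\subseteq B^{3\rho}_H(v)$, the real arena contains the arena of the deletion game. The latter always has at least two vertices, as otherwise Flipper could delete all of it.

\begin{proof}[Proof of Proposition~\ref{pro:lower}(a)]
Take $d$ from Lemma~\ref{lem:delete} for $t=2$. Let $G$ be a clique on more than $(m+1)d$ vertices with every edge subdivided once. In the $(2,d,m)$-deletion game, Runner picks only vertices of the original clique. A ball $B^2_{G-D}(v)$ around such a vertex misses at most $d$ of them. So at most $(m+1)d$ are unavailable in any round, and she survives.
\end{proof}

\subsection{The separating classes}

The \emph{cone} over a graph $F$ is obtained by adding an \emph{apex} adjacent to all vertices of $F$. For $n\ge10$ we define graphs $Y^n_0,Y^n_1,\dots$, starting with the edgeless graph $Y^n_0$ on $n$ vertices.

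Suppose $F=Y^n_j$ has vertices $1,\dots,q$. Free groups are residually finite, so there is a finite group $\Gamma$ with generators $g_1,\dots,g_q$ that satisfy no nontrivial reduced relation of length at most $n$. The graph $Y^n_{j+1}$ has vertex set $\Gamma$. For each $x\in\Gamma$, it contains a copy $F_x$ of $F$ on $xg_1,\dots,xg_q$, together with all edges between $x$ and $F_x$. Put $\YYY_j=\{Y^n_j:n\ge10\}$.

Consider the same construction in the free group. The stars with center $x$ and leaves $xg_1,\dots,xg_q$ partition the edges of the Cayley tree, so every block of the resulting graph lies in one cone. Each edge corresponds to a word of length at most two. If $n\ge4\rho+2$, then a ball of radius $\rho$ in $Y^n_{j+1}$ therefore induces the same graph as in the free version. Consequently,
\begin{equation}\label{eq:blocks}
\parbox{0.82\textwidth}{for $n\ge4\rho+2$, every block of the subgraph induced by a ball of radius $\rho$ in $Y^n_{j+1}$ is an induced subgraph of the cone over $Y^n_j$.}
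\end{equation}
The graph $K_{j+2,j+2}$ is $2$-connected and has diameter two. Applying~\eqref{eq:blocks} with $\rho=2$, we see by induction that $Y^n_j$ has no $K_{j+1,j+1}$ subgraph.

The upper bound uses two simulations.

\begin{lemma}[$\star$]\label{lem:blocks}
If Flipper wins the $(r,k,m)$-game on every block of $G$, then he wins the $(r,2k+3,m)$-game on $G$.
\end{lemma}

\begin{lemma}[$\star$]\label{lem:local}
If Flipper wins the $(r,k,m)$-game on $G[B^{2r}_G(v)]$ for every $v$, then he wins the $(r,(2r+1)k+1,m+1)$-game on $G$.
\end{lemma}

For the lower bound, Runner stays in the base of one cone until Flipper has spent all his memory there. She then moves to a new cone.

\begin{lemma}\label{lem:survive}
If $n>d\cdot(j+1)!$, then Runner survives the $(j,d,j)$-deletion game on $Y^n_j$.
\end{lemma}
\begin{proof}
For $j=0$ no ball is kept, and Runner picks any vertex that is not deleted. Assume the statement for $j$. Consider the $(j+1,d,j+1)$-deletion game on $Y=Y^n_{j+1}$, where $n>d\cdot(j+2)!$.

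Runner divides the play into epochs. Each epoch has a \emph{base} $x\in V(Y)$. The balls held at its start are \emph{old}, and those created during it are \emph{new}. She maintains the following invariant: every old ball $B^{j+1}_{Y-D}(v)$ satisfies $x\in B^j_{Y-D}(v)$. The first epoch has no old balls and an arbitrary base.

Let $D^*$ be the union of the deleted sets of the old balls. During the epoch, Runner follows her strategy for the $(j,(j+2)d,j)$-deletion game on $F_x$, which exists by induction. She treats an announced set $D$ as $(D\cup D^*)\cap V(F_x)$, and takes only the new balls into account. This is a legal play as long as Flipper holds at most $j$ new balls.

Her answer $u$ is legal in the real game. It avoids $D$. It is adjacent to $x$ and avoids $D^*$, so it lies in every old ball. For each new ball $B^{j+1}_{Y-D'}(v')$ held by Flipper, her strategy even ensures $u\in B^j_{Y-D'}(v')$.

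Suppose that Flipper holds $j+1$ new balls at the end of this round. Then he holds no others. Runner starts a new epoch with base $u$. The invariant holds for the ball just created, whose center is $u$, and for the others by the preceding paragraph.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:lower}(b)]
The class $\YYY_m$ is biclique-free. By Lemma~\ref{lem:survive}, for no $k$ does Flipper win the $(3m,k,m)$-game on all its members. So $\YYY_m\notin\Mem_m$.

We show by induction that $\YYY_j\in\Mem_{j+1}$. This is clear for $j=0$. Fix $r$, and suppose Flipper wins the $(r,k,j+1)$-game on every $Y^n_j$. He then wins on the cone over $Y^n_j$ with width $k+1$, by isolating the apex in every round. He also wins on its induced subgraphs.

Let $n\ge8r+2$. By~\eqref{eq:blocks} and Lemma~\ref{lem:blocks}, he wins the $(r,2k+5,j+1)$-game on every subgraph induced by a ball of radius $2r$ in $Y^n_{j+1}$. By Lemma~\ref{lem:local}, he wins on $Y^n_{j+1}$ with memory $j+2$ and width independent of $n$. On the finitely many remaining graphs he isolates all vertices at once.
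\end{proof}

\section{Algorithmic aspects}\label{sec:alg}

In Theorem~\ref{thm:main}(3), a ball is described by $s+1$ vertices and a table of bounded size. A position therefore takes $O(\log n)$ bits, and the game can be solved by brute force.

\begin{proposition}
Fix $r,s,m\ge1$. Given an $n$-vertex graph, one can decide in time $n^{O(sm)}$ whether Flipper wins the game of radius $r$ and memory $m$ with $s$-definable flips. If so, one can compute a winning strategy that depends only on the current position and minimizes the worst-case number of rounds.
\end{proposition}
\begin{proof}
There are $O(n^s)$ available flips and $O(n^{s+1})$ balls, hence $n^{O(sm)}$ positions and moves. Mark the positions whose arena is a singleton. At each later stage, mark the positions in which Flipper has a flip such that, after every answer, some way of discarding reaches a position marked earlier. The stages give the optimal numbers of rounds, and the witnessing moves give the strategy.
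\end{proof}

In particular, Flipper need not store the descent used in the proof of Theorem~\ref{thm:main}. The balls in his list are all he has to remember.

\section{Conclusion}\label{sec:concl}

Monadic dependence is characterized by a pursuit game of constant width and memory. It differs from bounded flip-width only in how many balls the pursuer may keep.

The memory in Theorem~\ref{thm:main} must be allowed to depend on the radius. Each class $\YYY_m$ is biclique-free and monadically dependent, and hence nowhere dense~\cite{RMS}. Subdivide every edge of its graphs $m$ times, and take the union over all $m$. The union is nowhere dense, since only finitely many values of $m$ matter at any fixed depth. It is therefore monadically dependent~\cite{AA}. It transduces every $\YYY_m$, so it belongs to no family $\Mem_m$.

Two questions remain. What are the obstructions to membership in $\Mem_m$ for $m\ge2$? And is $\Mem_m$ closed under the cover operation of~\cite{SBE}, as it is under transductions?

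\appendix

\section{Proof of Lemma~\ref{lem:delete}}

Put $c=t8^t$ and $L=8t+4kc+8$. Call a part of the flip \emph{large} if it has at least $L$ vertices. Call a vertex \emph{heavy} if it has at least $|P|/4$ neighbors in $G$ in some large part $P$.

A vertex with at least $|P|/4$ neighbors in a large part $P$ is a common neighbor of at least an $8^{-t}$ fraction of the $t$-subsets of $P$. Each such subset has fewer than $t$ common neighbors. So each large part accounts for at most $c$ heavy vertices. Let $D$ consist of the heavy vertices and the vertices of the parts that are not large. Then $|D|\le d:=k(c+L)$.

Let $uv$ be an edge of $G-D$, with $u\in P$ and $v\in P'$, where possibly $P=P'$. Both parts are large. If the pair $P,P'$ is not flipped, then $uv$ is an edge of $H$. Otherwise choose a vertex $b\in P'\setminus B^1_G(u)$ that is not heavy. This is possible because $|P'|/4+1+kc<|P'|$. Since neither $b$ nor $v$ is heavy, and $|P|/2+2<|P|$, there is a vertex $a\in P\setminus(B^1_G(b)\cup B^1_G(v))$. The pairs $ub$, $ba$ and $av$ are flipped non-edges of $G$, so they form a walk in $H$. \qed

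\section{Proof of Lemma~\ref{lem:blocks}}

Flipper announces $G$ and keeps the ball, which confines Runner to one component. Choose a root in this component. For a vertex $p$, let $T_p$ be the set of vertices of the component all of whose paths to the root contain $p$. We show by induction on $|T_p|$ that Flipper wins once the arena lies in $T_p$.

He isolates $p$ and keeps only the new ball. Either this ball is $\{p\}$ and he has won, or it lies in a component $C$ of $G[T_p]-p$. Let $Q\cup\{p\}$, with $Q\subseteq C$, be the block that contains $p$ and meets $C$. The sets $T_q$ for $q\in Q$ partition $C$, and all edges between distinct such sets belong to $G[Q]$. Let $\pi\colon C\to Q$ send $T_q$ to $q$.

Flipper simulates his strategy for $G[Q]$, as in Section~\ref{sec:trans}. The companion of a $k$-flip $H$ of $G[Q]$ is obtained from $G$ by replacing $G[Q]$ with $H$ and isolating $p$. This is a $(2k+3)$-flip. Its ball of radius $r$ around $v\in C$ lies in $C$, and $\pi$ maps it into $B^r_H(\pi(v))$. Whenever the simulated list is empty, Flipper keeps the latest ball, so the arena stays in $C$. Eventually the arena lies in some $T_q\subsetneq T_p$, and induction applies. \qed

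\section{Proof of Lemma~\ref{lem:local}}

Flipper announces $G$ and keeps the resulting ball $B^r_G(v)$ forever. Let $U=B^{2r}_G(v)$. Define the \emph{level} of a vertex as its distance from $v$ in $G$, truncated at $2r+1$.

With his other $m$ entries, Flipper simulates his strategy for $G[U]$. Given a $k$-flip $H$ of $G[U]$, its companion $H'$ coincides with $H$ on pairs in $U$ whose levels differ by at most one, and with $G$ on all other pairs. This is a $((2r+1)k+1)$-flip of $G$.

Every edge of $H'$ changes the level by at most one. Runner only picks vertices of level at most $r$. A path of length at most $r$ in $H'$ from such a vertex $u$ therefore stays in $U$ and uses only edges of $H$. So $B^r_{H'}(u)\subseteq B^r_H(u)$, as the simulation requires. \qed

\end{document}
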